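# A two moment theorem with optimal rate for sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Four Moment Theorem of Tao–Vu and K. Wang compares individual eigenvalues of two sample covariance matrices whose entries match to order four. Its error is $n^{-c_0}$ for a small $c_0$. We assume only two matching moments and obtain the error $n^{-1+\varepsilon}$, uniformly in the bulk and up to both soft edges, for Lipschitz test functions and for indicators of convex sets. To this accuracy the entry laws matter only through their average fourth cumulant, which acts by an explicit shift and an independent Gaussian dilation. Bernoulli entries are allowed, and the exponent $1$ is optimal.

## 1. Results

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). An *ensemble* is a $p\times n$ matrix $M=(\zeta_{ij})$ with independent entries in $\mathbb F$ such that $\mathbb E\zeta_{ij}=0$, $\mathbb E|\zeta_{ij}|^2=1$, and $\mathbb E\zeta_{ij}^2=0$ if $\beta=2$. The entries need not be identically distributed. Put
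$$y=p/n,\qquad X=M/\sqrt n,\qquad W=XX^*,$$
and let $\lambda_1\le\dots\le\lambda_p$ be the eigenvalues of $W$. Fix $\tau>0$ and $k\ge1$. We consider indices $i_1<\dots<i_k$ in either of two settings.

* **(A)** $\tau\le y\le1-\tau$, the moments $\mathbb E|\zeta_{ij}|^{C_0}$ are uniformly bounded, and the indices are arbitrary.
* **(B)** $\tau\le y\le1$, each moment of the entries is uniformly bounded, and $i_1\ge\tau p$.

### Previous results

Tao and Vu [TV] in the bulk, and Wang [W] up to the edge, proved that matching four moments entry by entry changes $\mathbb EG(n\lambda_{i_1},\dots,n\lambda_{i_k})$ by at most $n^{-c_0}$. Here $G$ has five derivatives bounded by $n^{c_0}$, and $c_0$ is small.

Pillai and Yin [PY] proved bulk and edge universality with two matching moments. Ding and Yang [DY] found the optimal tail condition for the largest eigenvalue. The best rate I know for general covariance matrices is $n^{-1/3+\varepsilon}$, for the largest eigenvalue, due to Schnelli and Xu [SX].

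More is known in the bulk for Wigner matrices.

* Landon and Sosoe [LS] computed the effect of the fourth cumulant on the mean and variance of one eigenvalue, with error $o(1)$ in local units.
* Bourgade [B] proved sharp relaxation estimates for gaps under Dyson Brownian motion.
* Using these, Zhang [Z] obtained the Kolmogorov rate $n^{-1/2+\varepsilon}$ for a gap, for entries supported on sufficiently many points. He conjectured the rate $n^{-1+\varepsilon}$, even for two-point laws.
* Bourgade and Huang [BH] identified the limiting point processes through loop equations, without Dyson Brownian motion.

### New results

Define
$$\kappa(M)=\frac1{np}\sum_{i,j}\Big(\mathbb E|\zeta_{ij}|^4-1-\frac2\beta\Big),\qquad h_t(\lambda)=n\log\lambda-\frac{t(\lambda-1-y)}{2y}.$$
Put $Y_i=h_{\kappa(M)}(\lambda_i)$ and $Y(M)=(Y_{i_1},\dots,Y_{i_k})$. The value of $Y$ on the negligible event $\lambda_{i_1}=0$ is immaterial.

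Let $\mathcal T$ consist of the indicators of convex Borel subsets of $\mathbb R^k$, together with the $1$-Lipschitz functions bounded by $1$. Write $\mathbf 1=(1,\dots,1)$.

**Theorem 1.** For every $\varepsilon>0$ there is $C_0=C_0(\varepsilon,k)$ such that the following holds in settings (A) and (B) for large $n$, uniformly in the indices. Let $M,M'$ be ensembles with the same $\mathbb F,p,n$, and suppose $\kappa=\kappa(M)\le\kappa'=\kappa(M')$. Let $\xi$ be an independent real standard Gaussian. Then
$$\sup_{G\in\mathcal T}\Big|\mathbb EG\Big(Y(M)+\sqrt{\tfrac{\kappa'-\kappa}{y}}\;\xi\mathbf 1\Big)-\mathbb EG\big(Y(M')\big)\Big|\le n^{-1+\varepsilon}.\tag{1}$$
Moreover, for every convex set $\mathcal C$ and every $r\ge0$,
$$\mathbb P\big(\operatorname{dist}(Y(M),\partial\mathcal C)\le r\big)\le n^\varepsilon(r+n^{-1}).\tag{2}$$

The corollaries below hold in the same settings.

**Corollary 2 (sharp Four Moment Theorem).** If $\kappa(M)=\kappa(M')$, then
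$$\big|\mathbb EG(n\lambda_{i_1},\dots,n\lambda_{i_k})-\mathbb EG(n\lambda'_{i_1},\dots,n\lambda'_{i_k})\big|\le n^{-1+\varepsilon}$$
whenever $G$ is $1$-Lipschitz and bounded by $1$, or is the indicator of a product of intervals.

Thus the conclusion of [W] holds for every $c_0<1/2$. It needs one derivative of $G$, no condition on third moments, and only the average of the fourth absolute moments.

**Corollary 3 (gaps).** For any two ensembles and $\tau p\le i\le(1-\tau)p$,
$$\sup_s\big|\mathbb P(\lambda_{i+1}-\lambda_i\le s)-\mathbb P(\lambda'_{i+1}-\lambda'_i\le s)\big|\le n^{-1+\varepsilon}.$$

This is the covariance analogue of the strong form of Zhang's conjecture.

**Corollary 4 (edge expansion).** Let $\gamma=(1\pm\sqrt y)^2$. Take the $k$ largest eigenvalues for the upper sign, and the $k$ smallest, in setting (A), for the lower sign. Put
$$A_a=n^{2/3}\Big(\lambda_{i_a}-\gamma\mp\frac{\kappa(M)\gamma}{\sqrt{np}}\Big),$$
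and let $A^{\rm G}$ be the same vector for Gaussian entries. If $G$ and its first three derivatives are bounded, then
$$\mathbb EG(A)=\mathbb EG(A^{\rm G})+\frac{\kappa(M)\gamma^2}{2y\,n^{2/3}}\,\mathbb E(\mathbf 1\cdot\nabla)^2G(A^{\rm G})+O(n^{-1+\varepsilon}).$$

**Proposition 5 (optimality).** Let $\tau\le y\le 1-\tau$. There are two real i.i.d. ensembles matching to order five such that, for every $\varepsilon>0$ and large $n$, the Kolmogorov distance between $\lambda_i$ and $\lambda_i'$ is at least $n^{-1-\varepsilon}$ for some $i$.

**Scope.** Unlike [W], I require $\mathbb E\zeta^2=0$ for complex entries, and $C_0$ depends on $\varepsilon$ and $k$. When $y\to1$, I assume all moments and exclude the hard edge. No claim is made about Wigner matrices.

### Method and credits

The proof is a Lindeberg replacement and does not use Dyson Brownian motion. It has three main steps.

1. Expected derivatives of very rough local statistics are bounded (Section 3).
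2. Making a few rows and columns Gaussian costs only about $1/n$. Their symmetries then determine the fourth order term of the replacement (Section 4).
3. Singular vectors have no lattice structure, which lets us pass from resolution $n^{-1/2}$ to $n^{-1}$ (Section 7).

I borrow entry replacement from [TV], cumulant expansions from [KKP], and regularised eigenvalues from [LLM]. High order expansion at the spectral scale $n^{-3/2+\varepsilon}$ comes from [Z], and iteration on unmatched indices from [SX]. Balancing a net against a small ball estimate comes from [RV, NTV].

## 2. Preliminaries

Fix $\varepsilon<1/100$. We prove Theorem 1 with $15\varepsilon$ in place of $\varepsilon$. Put
$$\delta=n^{-1/2+\varepsilon}.$$
A constant $\nu>0$ will be chosen last, small in terms of $\varepsilon$ and $k$.

We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le n^{C\nu}b$ for large $n$. The constant $C$ may depend on $\varepsilon$, $k$ and other fixed quantities, such as orders of derivatives. It never depends on $\nu$ or $n$. All bounds are uniform in indices and ensembles. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$.

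An ensemble is *admissible* if each entry is either standard Gaussian or bounded by $n^\nu$, and the fourth moments are bounded by a fixed constant. In setting (B) we also keep fixed bounds on all moments. Until Section 8, all ensembles are admissible.

### The external input

Let $\gamma_i$ be the $(i-\frac12)/p$ quantile of the Marchenko–Pastur law with parameter $y$. Let $d_i=n^{-2/3}\min(i,p+1-i)^{-1/3}$. Write $\sigma_i=\sqrt{\lambda_i}$, and let $u_i,v_i$ be the unit singular vectors, so that $Xv_i=\sigma_iu_i$.

**Rigidity and delocalisation.** *For fixed $c,\nu'>0$, an admissible ensemble satisfies w.o.p.*
$$|\lambda_i-\gamma_i|\le n^{\nu'}d_i,\qquad \|u_i\|_\infty^2+\|v_i\|_\infty^2\le n^{\nu'-1}\qquad\text{whenever }\gamma_i\ge c.\tag{3}$$

In setting (B) this is [BEKYY, Theorems 2.8 and 2.10, Remark 2.11]. In setting (A) it follows from the rigidity theorem and local law of [XYY] with $\Sigma=I$. These require bounded fourth moments and $|\zeta_{ij}|\le n^{1/2-\phi}$ for some fixed $\phi>0$. They allow errors $O(n^{-3})$ in the first two moments, so Gaussian entries are covered by truncation.

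### Good matrices

Let $\mathcal J$ consist of the $i_a$ and their neighbours in $\{1,\dots,p\}$. Choose $c_*=c_*(\tau)\in(0,1)$ with $\gamma_i\ge c_*$ for $i\in\mathcal J$. Put
$$H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad R(z)=(H-z)^{-1}.$$
Let $\mathcal G$ be the open set of *good* matrices, defined by three conditions:

* $\|X\|<3$;
* $|\lambda_i-\gamma_i|<n^\nu d_i$ whenever $\gamma_i\ge c_*/4$;
* $\max_{a,b}|R_{ab}(E+\mathrm i/n)|<n^\nu$ whenever $c_*/8\le E^2\le16$.

Consider a good matrix and this range of $E$. Taking imaginary parts shows that eigenvectors of $H$ have squared coordinates at most $n^{\nu-1}$, and that intervals of length $1/n$ contain $O(n^\nu)$ eigenvalues. For $0<\eta\le1/n$, the spectral decomposition gives
$$|R_{ab}(E+\mathrm i\eta)|\le|R_{ab}(E+\mathrm i/n)|+\frac{\max_c\operatorname{Im}R_{cc}(E+\mathrm i/n)}{n\eta}\prec\frac1{n\eta}.\tag{4}$$

**Lemma 6.** W.o.p., every matrix obtained from $X$ by changing at most $n^{1/4}$ entries, each by at most $n^{\nu-1/2}$, is good.

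*Proof.* Use (3) with $\nu'$ much smaller than $\nu$. The eigenvalues $\mu$ of $H$ with $\mu^2\ge c_*/16$ contribute at most $n^{C\nu'}\log n$ to $R_{ab}(E+\mathrm i/n)$. The others contribute $O(1)$. So w.o.p. $X$ satisfies the three conditions with $5/2$ and $n^{\nu/2}$ in place of $3$ and $n^\nu$.

The absolute values of the changes sum to at most $n^{\nu-1/4}$. By the Neumann series, the resolvent bound at most doubles along the segment joining the two matrices. Hence the relevant eigenvectors stay delocalised, and their eigenvalues move by $O(n^{2\nu-5/4})=o(1/n)$. ∎

### Smooth functions

View $\mathbb F^{p\times n}$ as a real Euclidean space with coordinates $x_r$. We write $\partial_e^\alpha$ for derivatives in the $\beta$ real coordinates of an entry $e$.

Every smooth function $\Phi$ used below is *tame*: $|\partial^\alpha\Phi(X)|\le(n+\|X\|)^{C_\alpha}$ everywhere. Therefore the complement of a w.o.p. event contributes $O(n^{-D})$ to its expectation, for every $D$. We use this without comment.

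For $\delta\le g\le1$, call $\Phi$ *$g$-smooth* if $\partial^\alpha\Phi\prec g^{-|\alpha|}$ on $\mathcal G$ for all $\alpha$, including $\alpha=0$. Call $\Phi$ *moderate* if $n^{-C}\Phi$ is $\delta$-smooth for some fixed $C$.

**Lemma 7.** Let $\psi$ be supported in $\{c_*/2\le E^2\le10\}$, with $|\psi^{(m)}|\le C_m(n/g)^m$ for all $m\ge0$. Suppose $X$ is good and $O_\prec(1)$ eigenvalues of $H$ lie in $\operatorname{supp}\psi$. Then
$$\partial^\alpha\psi(H)_{ab}\prec n^{-1}g^{-|\alpha|}.$$

*Proof.* Split $\psi$ smoothly into pieces supported on intervals of length $g/n$. A piece whose support contains no eigenvalue contributes zero near $X$. So only $O_\prec(1)$ pieces matter.

Let $m=|\alpha|$. Each piece has an almost analytic extension supported in $|\operatorname{Im}z|\le g/n$, whose $\bar\partial$ derivative is at most $C(n/g)(n|\operatorname{Im}z|/g)^{m+1}$. The derivative $\partial^\alpha R_{ab}$ is a bounded sum of products of $m+1$ resolvent entries. By (4) and the Helffer–Sjöstrand formula, each piece contributes $O_\prec\big((g/n)^2(n/g)g^{-m-1}\big)$, as required. ∎

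### Window functions and regularised eigenvalues

Let
$$I=\bigcup_{i\in\mathcal J}[\gamma_i-n^{3\nu}d_i,\ \gamma_i+n^{3\nu}d_i].$$
Fix a smooth $\varphi$ equal to $1$ on $I$, supported within $1/n$ of $I$, with $|\varphi^{(m)}|\le C_mn^m$. On $\mathcal G$, its support contains $O_\prec(1)$ eigenvalues of $W$. Let $a$ be a smooth function whose derivatives of every order $m\ge0$ are uniformly bounded on $[0,9]$. By Lemma 7,
$$\text{the entries of }\ n(a\varphi)(W),\quad n(a\varphi)(W)X,\quad n\varphi(X^*X)\ \text{ are 1-smooth.}\tag{5}$$

A *window function* is a function $F(X)=f(XX^*)$, where $f$ is smooth, conjugation invariant, and satisfies $\partial f/\partial\lambda_b=0$ whenever $\lambda_b\notin I$ and $\|X\|<3$. The matrix gradient $f'=f'(W)$ commutes with $W$, and $\nabla F=2f'X$. Hence, for $\|X\|<3$ and any $B$,
$$\langle\nabla F,B\rangle=\langle\nabla F,\ \varphi(W)B\varphi(X^*X)\rangle.\tag{6}$$

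Fix a smooth nondecreasing $q$ with $q=0$ on $(-\infty,0]$ and $q(1-u)=1-q(u)$. Put $\theta(u)=q((u+1)/2)$. For $i\in\mathcal J$, let $[a_i,b_i]$ have centre $n\log\gamma_i$ and half-length $n^{1+2\nu}d_i$. For bounded $t$, put $z_b=h_t(\lambda_b)+s$ and define
$$N_E=\sum_{b=1}^p\theta\Big(\frac{z_b-E}{g}\Big),\qquad \widetilde Y_i^g(t,s)=a_i+\int_{a_i}^{b_i}q\big(N_E-(p-i)\big)\,dE.$$

**Lemma 8.** Let $|s|\le n^\nu$ and $\delta\le g\le1$. Then $\widetilde Y_i^g$ is a window function, and on $\mathcal G$:

1. $|\widetilde Y_i^g-z_i|\le g$;
2. $\widetilde Y_i^g=z_i$ if $|z_b-z_i|>2g$ for all $b\ne i$;
3. $\partial^\alpha\widetilde Y_i^g\prec g^{1-|\alpha|}$ for $|\alpha|\ge1$.

*Proof.* The derivative in $\lambda_b$ vanishes unless $z_b$ is within $g$ of $[a_i,b_i]$, which forces $\lambda_b\in I$.

On $\mathcal G$ we have $[z_i-g,z_i+g]\subset[a_i,b_i]$. The integrand equals $1$ for $E\le z_i-g$ and $0$ for $E\ge z_i+g$. This gives assertion 1. Assertion 2 follows from $\int_{-1}^1q(\theta(u))\,du=1$.

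A first derivative of $N_E$ is $n/g$ times a bounded combination of entries of some $\psi(H)$ as in Lemma 7. So $\partial^\alpha N_E\prec g^{-|\alpha|}$ for $|\alpha|\ge1$. Derivatives of the integrand vanish when $|E-z_i|>g$, and assertion 3 follows. ∎

### Expansion in one entry

**Lemma 9.** Let $\Phi$ be moderate. Let $X,X'$ differ only in the law of the entry $e$, and let $x_r$ be a real coordinate of that entry. For every $D$ there is $m$, independent of $\nu$, such that
$$\mathbb E\Phi(X')-\mathbb E\Phi(X)=\sum_{3\le|\alpha|\le m}c_\alpha n^{-|\alpha|/2}\,\mathbb E\partial_e^\alpha\Phi(X)+O_\prec(n^{-D}),\tag{7}$$
$$\beta n\,\mathbb E[x_r\Phi]=\mathbb E\partial_r\Phi+\sum_{2\le|\alpha|\le m}\tilde c_\alpha n^{-(|\alpha|-1)/2}\,\mathbb E\partial_e^\alpha\Phi+O_\prec(n^{-D}).\tag{8}$$
Here $c_\alpha,\tilde c_\alpha\prec1$, and $c_\alpha=(\mathbb E\zeta_e'^{\,\alpha}-\mathbb E\zeta_e^\alpha)/\alpha!$ for $|\alpha|=4$.

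*Proof.* Consider the formal power series $P_\zeta(u)=\sum_\alpha\mathbb E\zeta_e^\alpha\,u^\alpha/\alpha!=1+|u|^2/(2\beta)+\cdots$. Let $c_\alpha$ and $\tilde c_\alpha$ be the coefficients of $P_{\zeta'}/P_\zeta$ and $\beta\partial_rP_\zeta/P_\zeta$.

Taylor expand every term of (7) and (8) about $x_e=0$. By independence, the polynomial parts of the two sides agree up to the order of truncation. By Lemma 6, the remainders are $O_\prec(n^C(\sqrt n\delta)^{-m})=O_\prec(n^{C-\varepsilon m})$, with $C$ independent of $m$. ∎

## 3. Integration by parts

A derivative of a $\delta$-smooth window function can cost $\delta^{-1}$ pointwise. In expectation this cost disappears.

**Proposition 10.** Let $F$ be a $\delta$-smooth window function. Let $\Psi$ be $g$-smooth and supported in a closed set $\mathcal A$. For all $\alpha$ and $D$,
$$\mathbb E[\Psi\,\partial^\alpha F]\prec g^{-|\alpha|}P,\qquad\text{where }P=\mathbb P(X\in\mathcal A)+n^{-D}.$$

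*Proof.* Put $w(l,m)=1+(g/\delta)^mn^{-l\varepsilon}$. We show that, for all integers $l,m\ge0$, all such $\Psi$ and all $|\alpha|=m$,
$$g^m\,\mathbb E[\Psi\partial^\alpha F]\prec P\,w(l,m).\tag{9}$$
Taking $l\ge m/(2\varepsilon)$ then proves the proposition.

If $l=0$ or $m=0$, (9) follows from the pointwise bounds. Assume (9) for $l$ and all orders, and for $l+1$ and all orders below $m$. We prove it for $(l+1,m)$.

Write $\partial^\alpha=\partial^{\alpha'}\partial_{r_0}$. Let $B$ be the coordinate matrix of $r_0$, and put $V=\varphi(W)B\varphi(X^*X)$. By (6), $\partial_{r_0}F=\sum_rV_r\partial_rF$. By (5), the functions
$$n^2V_r\qquad\text{and}\qquad n\sum_rx_rV_r=n\langle\varphi(W)^2X,B\rangle\tag{10}$$
are $1$-smooth. Leibniz' rule gives
$$\Psi\partial^\alpha F=\sum_r\partial_r\big(\Psi V_r\partial^{\alpha'}F\big)+\text{lower terms}.$$
The lower terms are boundedly many averages over $r$ of expressions $g^{-1}\Psi'\partial^{\alpha''}F$. Here $|\alpha''|<m$, and $\Psi'$ is $g$-smooth and supported in $\mathcal A$. They are controlled by the hypothesis for $l+1$.

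Apply (8) to each term of the sum. The leading terms add up to
$$\beta\,\mathbb E\Big[\Psi\Big(n\sum_rx_rV_r\Big)\partial^{\alpha'}F\Big],$$
which is again a lower term by (10).

The terms of order $j\ge2$ in (8) give averages of
$$n^{-(j-1)/2}g^{-(j-j')}\,\mathbb E[\Psi'\partial^{\alpha''}F],\qquad |\alpha''|=m-1+j',\quad0\le j'\le j.$$
Multiply by $g^m$ and use the hypothesis for $l$. Each such term is
$$\prec(\sqrt ng)^{-(j-1)}P\,w(l,m+j-1)\le P\big(1+(g/\delta)^mn^{-l\varepsilon}(\sqrt n\delta)^{-(j-1)}\big)\le P\,w(l+1,m).$$
This completes the induction. ∎

Call a moderate function $\Phi$ *regular* if $\mathbb E\partial^\alpha\Phi\prec1$ for every $\alpha$ and every admissible ensemble. Derivatives and averages of regular functions are regular. We need three further facts. In them, $F=f(XX^*)$ is a $\delta$-smooth window function and $\mathbf x_j$ is the $j$-th column of $X$.

**(R1)** If $\Psi$ is $1$-smooth, then $\Psi\partial^\alpha F$ is regular. This is Proposition 10 with $g=1$. In particular $\mathbf x_j^*Wf'\mathbf x_j=\frac12\langle\nabla F,W\mathbf x_je_j^*\rangle$ is regular, by (5) and (6).

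**(R2)** For $a$ as in (5), define
$$S_aF=\frac1n\sum_ba(\lambda_b)\lambda_b\frac{\partial f}{\partial\lambda_b}=\frac1{2n}\big\langle\nabla F,(a\varphi)(W)X\big\rangle\qquad(\|X\|<3).$$
This is again a window function. By (5), every $S_{a_1}\cdots S_{a_m}F$ is a bounded sum of averages of terms as in (R1). So it is regular.

**(R3)** The operator $T_{jl}=\mathbf x_l\cdot\nabla_{\mathbf x_j}$ preserves regularity. Indeed, $\partial^\alpha T_{jl}\Phi-T_{jl}\partial^\alpha\Phi$ is a bounded sum of derivatives of $\Phi$. Also $T_{jl}\partial^\alpha\Phi$ is a sum of $\beta p$ terms $x_r\partial^{\alpha'}\Phi$, and each has expectation $O_\prec(1/n)$ by (8).

## 4. The fourth derivative

A *line* is a row or a column. A function is *even* or *odd* in a line according to its behaviour when that line changes sign.

**Lemma 11.** Let $\Phi$ be regular, and either even or odd in each line.

(a) If $\Phi$ is odd in some line, then $\mathbb E\Phi\prec n^{-3/2}$.

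(b) If $\Phi$ is even in every line, then in the situation of Lemma 9,
$$\mathbb E\Phi(X')-\mathbb E\Phi(X)=n^{-2}\sum_{|\alpha|=4}c_\alpha\mathbb E\partial_e^\alpha\Phi(X)+O_\prec(n^{-3})=O_\prec(n^{-2}).\tag{11}$$

*Proof.* (a) We prove $\mathbb E\Phi\prec n^{-j/2}+n^{-3/2}$ for all such $\Phi$, by induction on $j$. The case $j=0$ is regularity.

Take a line in which $\Phi$ is odd and replace its entries by Gaussians, one at a time. The final expectation is zero. By (7), the replacement at $e$ produces terms $O_\prec(n^{-3/2})\mathbb E\partial_e^\alpha\Phi$.

The function $\partial_e^\alpha\Phi$ is still odd in some line, unless the odd lines of $\Phi$ are exactly the row and the column of $e$. That happens for at most one $e$. Hence
$$\mathbb E\Phi\prec n\cdot n^{-3/2}(n^{-j/2}+n^{-3/2})+n^{-3/2}.$$
Three steps prove (a).

(b) Apply (a) to the terms of orders $3$ and $5$ in (7). The terms of order at least $6$ are $O_\prec(n^{-3})$ by regularity. ∎

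Write $\approx$ for equality up to $O_\prec(1/n)$. For regular functions that are even in every line, (11) has two consequences.

* **Gaussian lines.** Up to $\approx$, an expectation is unchanged when boundedly many lines are made Gaussian.
* **Exchangeability.** Up to $\approx$, it is unchanged when boundedly many rows, or columns, of the argument are permuted. Indeed, once those lines are Gaussian, the permutation preserves the law.

**Proposition 12.** Let $F$ be a $\delta$-smooth window function. For every entry $e$, the following quartic forms in $u\in\mathbb F\cong\mathbb R^\beta$ agree coefficientwise up to $O_\prec(1/n)$:
$$\frac1{24}\mathbb E(u\cdot\partial_e)^4F\approx\frac{|u|^4}{2y^2}\,\mathbb E\big[S_1^2F+S_{\lambda-1-y}F\big].\tag{12}$$

*Proof.* Let $e=(i,j)$, $i'\ne i$ and $l\ne j$. Put $x=\mathbf x_j$, $z=\mathbf x_l$ and $B=xz^*+zx^*$. Write $f''$ for the Hessian of $f$ at $W$. The chain rule gives
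$$T_{jj}F=2x^*f'x,\qquad T_{jj}^2F=4f''[xx^*,xx^*]+4x^*f'x,\qquad T_{jj}T_{ll}F=4f''[xx^*,zz^*],$$
$$T_{jl}F=2\operatorname{Re}z^*f'x,\qquad T_{jl}^2F=f''[B,B]+2z^*f'z.$$
By (R1) and (R3), the three Hessian expressions, $x^*f'x$ and $x^*Wf'x$ are regular. They are even in every line. So both consequences of (11) apply to them, as well as to the fourth derivatives $\partial_e^\alpha F$ and $\Delta_{ij}\Delta_{i'j}F$. Here $\Delta_{ij}$ is the Laplacian in one entry.

*Step 1: two Gaussian rows.* If rows $i,i'$ are Gaussian, orthogonal or unitary invariance gives
$$\tfrac1{24}\mathbb E(u\cdot\partial_{ij}+u'\cdot\partial_{i'j})^4F=A\,(|u|^2+|u'|^2)^2$$
for a number $A$. Applying $\Delta_u\Delta_{u'}$ gives $8\beta^2A=\mathbb E\Delta_{ij}\Delta_{i'j}F$. By exchangeability,
$$8\beta^2A\approx p^{-2}\,\mathbb E\Delta_x^2F,\qquad\text{where }\Delta_x=\sum_i\Delta_{ij}.$$

Now make $x$ Gaussian, and differentiate $\mathbb Ef(W+(r-1)xx^*)$ twice at $r=1$. The heat equation gives $\mathbb E\Delta_x^2F=(2\beta n)^2\,\mathbb Ef''[xx^*,xx^*]$. Thus the left side of (12) is $\approx A|u|^4$, with
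$$A\approx\frac1{2y^2}\,\mathbb Ef''[xx^*,xx^*].\tag{13}$$

*Step 2: two Gaussian columns.* If $x,z$ are Gaussian, the substitution $(x,z)\mapsto(x+z,x-z)/\sqrt2$ preserves both the law and $W$. It sends $B$ to $xx^*-zz^*$. Hence, in any admissible ensemble,
$$\mathbb Ef''[xx^*,xx^*]\approx\mathbb Ef''[xx^*,zz^*]+\tfrac12\mathbb Ef''[B,B].\tag{14}$$
Average the first term on the right over pairs of columns. The diagonal pairs contribute $O_\prec(1/n)$, so
$$\mathbb Ef''[xx^*,zz^*]\approx n^{-2}\,\mathbb Ef''[W,W]=\mathbb E[S_1^2F-n^{-1}S_1F]\approx\mathbb ES_1^2F.\tag{15}$$

*Step 3: one Gaussian column.* Let $x$ be Gaussian. Integrating by parts in $x$, in the direction $z$, gives
$$\tfrac12\mathbb ET_{jl}^2F=\beta n\,\mathbb E\big[\operatorname{Re}(z^*x)\operatorname{Re}(z^*f'x)\big]=n\,\mathbb E\operatorname{Re}\big[(x^*z)(z^*f'x)\big].$$
For $\beta=2$, the second equality uses the symmetry $x\mapsto\mathrm ix$.

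Average over $l\ne j$ and use $\sum_{l\ne j}\mathbf x_l\mathbf x_l^*=W-xx^*$. This yields
$$\tfrac12\mathbb Ef''[B,B]\approx\frac n{n-1}\,\mathbb E\big[x^*Wf'x-|x|^2x^*f'x\big]-\mathbb ES_1F.$$
Another Gaussian integration by parts gives
$$\mathbb E\big[(|x|^2-y)\,x^*f'x\big]=(\beta n)^{-1}\,\mathbb ET_{jj}(x^*f'x)\approx0.$$
By exchangeability, $\mathbb Ex^*f'x\approx\mathbb ES_1F$ and $\mathbb Ex^*Wf'x\approx\mathbb ES_\lambda F$. Therefore
$$\tfrac12\mathbb Ef''[B,B]\approx\mathbb ES_{\lambda-1-y}F.$$
Together with (13)–(15), this proves (12). ∎

## 5. Comparison at resolution $\delta$

Given two ensembles, put $\bar\kappa=\max(\kappa,\kappa')$ and $s(t)=\sqrt{(\bar\kappa-t)/y}\;\xi$ for $t\le\bar\kappa$. Let
$$\widetilde Z=\big(\widetilde Y_i^\delta(\kappa,s(\kappa))\big)_{i\in\mathcal J},$$
evaluated at $X$. Define $\widetilde Z'$ in the same way from $X'$ and $\kappa'$.

**Proposition 13.** If $G:\mathbb R^{\mathcal J}\to\mathbb R$ satisfies $|\partial^\alpha G|\le C_\alpha\delta^{-|\alpha|}$ for all $\alpha$, then
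$$\mathbb EG(\widetilde Z)-\mathbb EG(\widetilde Z')\prec n^{-1}.$$

*Proof.* Put $F_{t,s}=G(\widetilde Y^\delta(t,s))$. For $|s|\le n^\nu$, this is a $\delta$-smooth window function by Lemma 8. Larger values of $s$ contribute negligibly below, because $\xi$ is Gaussian and all derivatives have polynomial bounds uniform in $s$.

The function $F_{t,s}$ depends on $t,s,X$ only through the numbers $h_t(\lambda_b)+s$. Hence
$$\partial_sF=S_{a_1}F,\qquad\partial_tF=S_{a_2}F,\qquad a_1=\Big(1-\frac{t\lambda}{2p}\Big)^{-1},\qquad a_2=-\frac{\lambda-1-y}{2y}\,a_1.$$
By (R2), all derivatives of $F$ in $(t,s)$ are regular. The function $n(a_1-1)$ and its derivatives are bounded on $[0,9]$, so (R2) also gives
$$\mathbb E\big[S_1^2F+S_{\lambda-1-y}F\big]\approx\mathbb E\big[\partial_s^2F-2y\,\partial_tF\big].\tag{16}$$

Replace the entries of $X$ by those of $X'$ one at a time. First make all the replacements that decrease the fourth absolute moment. The intermediate ensembles $X^m$ then have average cumulants $\kappa_m\le\bar\kappa$.

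Put $U_m(t)=\mathbb EF_{t,s(t)}(X^m)$. By the heat equation,
$$U_m'(t)=\mathbb E\Big[\Big(\partial_t-\frac1{2y}\partial_s^2\Big)F\Big]_{s=s(t)},\qquad U_m''(t)\prec1.$$

At step $m$, the fourth absolute moment of the replaced entry changes by $yn^2(\kappa_{m+1}-\kappa_m)=O(1)$. So (11), (12) and (16) give
$$U_{m+1}(t)-U_m(t)=-(\kappa_{m+1}-\kappa_m)\,U_m'(t)+O_\prec(n^{-3}).$$
Take $t=\kappa_{m+1}$ and apply Taylor's formula to $U_m$. We obtain
$$U_{m+1}(\kappa_{m+1})=U_m(\kappa_m)+O_\prec(n^{-3}).$$
Summing over the $np$ steps proves the proposition. ∎

## 6. Level repulsion

**Lemma 14.** If $i,i+1\in\mathcal J$ and $g\ge\delta$, then $\mathbb P(Y_{i+1}-Y_i\le g)\prec g^2$.

*Proof.* First take Gaussian entries. The ordered eigenvalues have the Wishart density, proportional to
$$\prod_{a<b}(\lambda_b-\lambda_a)^\beta\prod_a\lambda_a^{\beta(n-p+1)/2-1}e^{-\beta n\lambda_a/2}.$$
On $\mathcal G$, every interval of length $1/n$ in $[c_*/2,9]$ contains at most $m=\lceil Cn^\nu\rceil$ eigenvalues. So there is $j\in(i,i+m]$ with $j=p$ or $\lambda_{j+1}-\lambda_j\ge1/(nm)$.

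Fix $j$, and condition on everything except a common translation of the block $\lambda_{i+1},\dots,\lambda_j$. The gap $u=\lambda_{i+1}-\lambda_i$ then has a density $u^\beta w(u)$.

Let $\ell=n^{-1-C'\nu}$ with $C'$ large. Suppose the fibre contains a good configuration with this $j$ and with $u\le\ell$. We bound $(\log w)'$ from below on $(0,\ell)$. Eigenvalues to the left of the block contribute positively. Those to the right, and the potential, contribute $O_\prec(n)$. Thus $(\log w)'\ge-1/\ell$, and $w(u)\le e\,w(u')$ for $u\le u'\le\ell$.

On such a fibre, the conditional probability of $u\le r$ is therefore at most $e(r/\ell)^{\beta+1}$, for $r\le\ell$. Summing over $j$ proves the Gaussian case.

For a general ensemble, apply Proposition 13 with $M'$ Gaussian and $G(z)=1-q((z_{i+1}-z_i)/g-3)$. By Lemma 8,
$$\mathbb P(Y_{i+1}-Y_i\le g)\le\mathbb P(Y'_{i+1}-Y'_i\le6g)+O_\prec(n^{-1})\prec g^2.\qquad∎$$

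## 7. Removing the smoothing

In this section we fix one ensemble. We abbreviate $\sigma_{i_a},u_{i_a},v_{i_a},Y_{i_a}$ to $\sigma_a,u_a,v_a,Y_a$, and write $\widetilde Y^g=(\widetilde Y^g_{i_a}(\kappa,0))_{a\le k}$. At a simple singular value,
$$\nabla Y_a=n\,c(\sigma_a)\,u_av_a^*,\qquad c(\sigma)=2/\sigma-\kappa\sigma/p.\tag{17}$$
On $\mathcal G$ we have $1/2\le c(\sigma_a)\le C$.

Put $U_a=\sqrt n\,u_a$ and $V_a=\sqrt n\,v_a$. For $\omega\in\mathbb R^k$, the gradient of $\omega\cdot Y$ with respect to $\zeta_{ij}$ is
$$s_{ij}=n^{-1/2}\sum_a\omega_a\,c(\sigma_a)\,U_a(i)\overline{V_a(j)}.\tag{18}$$

Let $\widehat\zeta_e(s)=\mathbb Ee^{\mathrm i\langle s,\zeta_e\rangle}$ for $s\in\mathbb F$. This function is $1$-Lipschitz. Since the fourth moments are bounded, there is $c>0$ with
$$|\widehat\zeta_e(s)|\le e^{-c|s|^2}\qquad\text{for }|s|\le c.\tag{19}$$

### Absence of lattice structure

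**Lemma 15.** Fix $\omega$ with $n^{1/2-\varepsilon}\le|\omega|\le n^{1-13\varepsilon}$. W.o.p., at least $n^{2-2\nu}$ entries $e$ satisfy
$$|\widehat\zeta_e(s_e)|\le1-n^{-4\varepsilon}.\tag{20}$$

*Proof.* Let $N=n+p$. Partition the space of data $(\sigma_a,U_a,V_a)_{a\le k}\in\mathbb R^k\times\mathbb F^{kN}$ into cubes of side $\delta$.

*Step 1: the probability of a cube.* We claim that
$$\mathbb P(X\in\mathcal G\text{ and its data lie in a given cube})\le\delta^{\beta kN}(\log n)^{CN}.\tag{21}$$
If the event is nonempty, fix data $(\hat\sigma_a,\sqrt n\hat u_a,\sqrt n\hat v_a)$ in the cube that come from a good matrix. Define residuals in $\mathbb F^k$, one for each row and each column:
$$\big((M\hat v_a-\sqrt n\hat\sigma_a\hat u_a)(i)\big)_a,\qquad\big((M^*\hat u_a-\sqrt n\hat\sigma_a\hat v_a)(j)\big)_a.$$
On the event in (21), their squared norms sum to at most $Cn\delta^2$.

Choose a set $\mathsf C$ of at most $2n/\log n$ columns on which the Gram matrix of the $\hat v_a$ is at least $(2\log n)^{-1}\mathrm{Id}$. Such a set exists: select columns independently with probability $1/\log n$, and use delocalisation and Chebyshev's inequality. Choose a set $\mathsf R$ of rows for the $\hat u_a$ in the same way.

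Condition on the entries in $\mathsf R\times\mathsf C$ and $\mathsf R^c\times\mathsf C^c$. The residuals of the rows outside $\mathsf R$ and the columns outside $\mathsf C$ now depend on disjoint sets of entries. Hence they are independent.

Let $\varrho$ be one of them. By (19) and delocalisation, its characteristic function at $\eta\in\mathbb F^k$ has modulus at most $e^{-c'|\eta|^2/\log n}$ when $|\eta|\le n^{1/2-\varepsilon/2}$. Average over a Gaussian $\eta$ whose real coordinates have variance $2/\delta^2$. This gives
$$\mathbb Ee^{-|\varrho|^2/\delta^2}\le C(\delta\sqrt{\log n})^{\beta k}+Ce^{-n^\varepsilon/8}\le C'(\delta\sqrt{\log n})^{\beta k}.$$
There are at least $N-4n/\log n$ independent residuals, and $\delta^{-n/\log n}\le e^n$. So Markov's inequality proves (21).

*Step 2: the resonant set.* Let $\mathcal B_e=\{s:|\widehat\zeta_e(s)|>1-n^{-4\varepsilon}\}$. With $\zeta_e^\circ$ an independent copy of $\zeta_e$, we have
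$$1-|\widehat\zeta_e(s)|^2=\mathbb E\big(1-\cos\langle s,\zeta_e-\zeta_e^\circ\rangle\big).$$
Also $1-\cos(a-b)\le2(1-\cos a)+2(1-\cos b)$. Hence $s,s'\in\mathcal B_e$ implies $1-|\widehat\zeta_e(s-s')|^2\le8n^{-4\varepsilon}$.

By (19), either $|s-s'|\le Cn^{-2\varepsilon}$ or $|s-s'|>c$. Let $\mathcal B_e^+$ be the $n^{-2\varepsilon}$-neighbourhood of $\mathcal B_e$. It follows that $\mathcal B_e^+$ meets each ball of radius $r$ in measure at most $C(n^{-2\varepsilon}(1+r))^\beta$.

*Step 3: counting cubes.* Relabel so that $|\omega_1|\ge|\omega|/\sqrt k$. Fix a row $i$. Consider good matrices with $|U_1(i)|\ge1/2$ and with $s_{ij}\in\mathcal B_{ij}$ for at least $n/2$ columns $j$.

Fix this set of columns, in at most $2^n$ ways. Fix also the cell containing $(\sigma_a)$, in $O(\delta^{-k})$ ways, and evaluate (18) with the $\sigma_a$ at the centre of that cell.

Across a cube, (18) varies by $O_\prec(|\omega|\delta/\sqrt n)=o(n^{-2\varepsilon})$. So every point $(U,V)$ of a cube that occurs has these properties:

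* all its coordinates are at most $n^\nu$ in modulus;
* $|U_1(i)|\ge1/4$;
* $s_{ij}\in\mathcal B_{ij}^+$ for each chosen column $j$.

The coefficient of $\overline{V_1(j)}$ in (18) has modulus at least $cn^{-\varepsilon}$. Fix all coordinates other than $V_1$. By Step 2, each chosen $V_1(j)$ is confined to a set of measure at most
$$C\big(n^{-2\varepsilon}(n^\varepsilon+n^\nu)\big)^\beta\le Cn^{-\varepsilon}.$$
By Fubini's theorem, the number of cubes is at most $\delta^{-\beta kN}(Cn^\nu)^{\beta kN}(Cn^{-\varepsilon})^{n/2}$.

Multiply by (21) and sum over all choices, including $i$. If $\nu\le\varepsilon/(20k)$, the total probability is at most $e^{-n}$.

Finally, on $\mathcal G$ we have $\sum_i|U_1(i)|^2=n$ and $|U_1(i)|^2\le2n^\nu$. So at least $\frac38n^{1-\nu}$ rows have $|U_1(i)|\ge1/2$. W.o.p., each of them contains at least $n/2$ entries satisfying (20). ∎

### Decomposition according to the smallest gap

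Let $\mathfrak d$ be the minimum of $Y_{i+1}-Y_i$ over the pairs $\{i,i+1\}\subset\{1,\dots,p\}$ that meet $\{i_1,\dots,i_k\}$. Taking the product over the same pairs, put
$$b_g=\prod q\Big(\frac{\widetilde Y_{i+1}^g(\kappa,0)-\widetilde Y_i^g(\kappa,0)}{g}-10\Big).$$
This function is $g$-smooth. On $\mathcal G$, it vanishes if $\mathfrak d\le8g$ and equals $1$ if $\mathfrak d\ge13g$.

Let $g$ run through $1,\frac12,\frac14,\dots,g_0$, where $g_0\in[n^{-1/2+7\varepsilon},2n^{-1/2+7\varepsilon})$. Put $\chi_1=b_1$, and $\chi_g=b_g-b_{2g}$ for $g<1$.

Then $\chi_g\ge0$ on $\mathcal G$. By Lemma 8, $\widetilde Y^g=Y$ near every point of $\mathcal G\cap\operatorname{supp}\chi_g$. By Lemma 14,
$$\mathbb P(X\in\operatorname{supp}\chi_g)\prec g^2,\qquad\mathbb P\Big(\sum_g\chi_g\ne1\Big)\prec n^{-1+14\varepsilon}.\tag{22}$$

Define positive measures on $\mathbb R^k$ by $\mu_g(\cdot)=\mathbb E[1_{\mathcal G}\,\chi_g\,1(Y\in\cdot)]$. Fix a real even Schwartz function $K$ with $\widehat K=1$ on the unit ball. Put $K_\delta=\delta^{-k}K(\cdot/\delta)$ and $f_g=\mu_g*K_\delta$.

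**Lemma 16.**

(a) $\|\nabla f_g\|_{L^1}\prec g$.

(b) $|\widehat\mu_g(\omega)|\le n^{-2k-3}$ whenever $\delta^{-1}\le|\omega|\le gn^{1-13\varepsilon}$.

*Proof.* (a) By duality, it suffices to show $\int\partial_aG\,d\mu_g\prec g$ for $G=G_0*K_\delta$ with $|G_0|\le1$. The function $F=G(\widetilde Y^g)$ is a $\delta$-smooth window function.

The gradients (17) are mutually orthogonal and have norm at least $n/2$. So on $\mathcal G$,
$$\chi_g\,\partial_aG(Y)=\chi_g\frac{\langle\nabla F,\nabla\widetilde Y_a^g\rangle}{|\nabla\widetilde Y_a^g|^2}=\frac1{n^2}\sum_r\Psi_r\,\partial_rF,$$
where
$$\Psi_r=\chi_g\,\partial_r\widetilde Y_a^g\;w\big(n^{-2}|\nabla\widetilde Y_a^g|^2\big).$$
Here $w$ is a fixed smooth function with $w(u)=1/u$ for $u\ge1/4$. By Lemma 8, each $\Psi_r$ is $g$-smooth. Proposition 10 and (22) give the bound $g^{-1}g^2=g$.

(b) Put $L=\lceil n^{6\varepsilon}\rceil$. Let $S$ be a uniformly random set of $L$ entries, independent of $X$. Let $X^0$ be $X$ with the entries in $S$ set to zero. By Lemma 6, the segment from $X^0$ to $X$ is good w.o.p.

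Put $\Theta=\omega\cdot\widetilde Y^g$, and let $s_e^0$ be its gradient with respect to $\zeta_e$ at $X^0$. Expand about $X^0$ in the variables $\zeta_S=(\zeta_e)_{e\in S}$. The term or remainder of order $m$ in $\chi_g$ is
$$\prec\big(L/(\sqrt ng)\big)^m\prec n^{-\varepsilon m}.$$
For $m\ge2$, the term or remainder of order $m$ in $\Theta$ is
$$\prec|\omega|\,g\,\big(L/(\sqrt ng)\big)^m\prec n^{-\varepsilon(m-1)}.$$

Expand also the exponential of the nonlinear part of $\Theta$. For small $\nu$ we obtain, w.o.p.,
$$\chi_ge^{\mathrm i\Theta}=\exp\Big(\mathrm i\Theta(X^0)+\mathrm i\sum_{e\in S}\langle s_e^0,\zeta_e\rangle\Big)\,\Pi(\zeta_S)+O(n^{-2k-4}).\tag{23}$$
Here $\Pi$ is a polynomial in the real coordinates of $\zeta_S$, of degree bounded in terms of $\varepsilon$ and $k$. Its coefficients depend only on $(S,X^0)$ and are polynomially bounded.

Let $\mathcal E$ be the event that at least $n^{5\varepsilon}$ entries $e\in S$ satisfy $|\widehat\zeta_e(s_e^0)|\le1-\frac12n^{-4\varepsilon}$. It depends only on $(S,X^0)$.

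Condition on $(S,X^0)$. Each monomial of $\Pi$ involves boundedly many entries, and every other entry of $S$ contributes its characteristic function. So the main term of (23), restricted to $\mathcal E$, has expectation of modulus at most
$$n^C\big(1-\tfrac12n^{-4\varepsilon}\big)^{n^{5\varepsilon}-C}.$$
This is smaller than every power of $n$.

It remains to treat $\mathcal E^c$. By Lemma 15 and the hypergeometric tail bound, w.o.p. at least $n^{5\varepsilon}$ entries of $S$ satisfy (20). If $\chi_g(X)\ne0$ and the segment is good, then $s_e$ is the gradient of $\Theta$ at $X$, and
$$|s_e-s_e^0|\prec\frac{|\omega|L}{ng}\prec n^{-7\varepsilon}.$$
Hence $\chi_g1_{\mathcal E^c}=0$ w.o.p. This proves (b). ∎

**Proposition 17.** Uniformly in $G\in\mathcal T$,
$$\mathbb EG(Y)-\mathbb E(G*K_\delta)(Y)\prec n^{-1+14\varepsilon}.$$
Also $\mathbb P(\operatorname{dist}(Y,\partial\mathcal C)\le r)\prec r+n^{-1+14\varepsilon}$ for every convex $\mathcal C$.

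*Proof.* Fix $g$ and put $\rho=n^{-1+13\varepsilon}/g$. Let $Q$ be a Schwartz probability density whose Fourier transform is supported in the unit ball, and let $Q_\rho=\rho^{-k}Q(\cdot/\rho)$.

The Fourier transform of $(\mu_g-f_g)*Q_\rho$ is supported in $\delta^{-1}\le|\omega|\le\rho^{-1}$. By Lemma 16(b), this function is $O(n^{-k-3})$ uniformly. Since $\mu_g$ is supported in a ball of radius $O(n)$ and the kernels decay rapidly, its $L^1$ norm is $O(n^{-3})$. Lemma 16(a) now gives
$$\|\mu_g*Q_\rho-f_g\|_{L^1}\le O(n^{-3})+C\rho\|\nabla f_g\|_{L^1}\prec\rho g=n^{-1+13\varepsilon}.\tag{24}$$

We claim that, for $G\in\mathcal T$,
$$\int G\,d\mu_g-\int Gf_g\prec n^{-1+14\varepsilon}.\tag{25}$$
For Lipschitz $G$, convolving $\mu_g$ with $Q_\rho$ changes the integral by $O_\prec(\rho g^2)$. So (25) follows from (24).

For convex sets we use the inequality
$$\int_{\operatorname{dist}(z,\partial\mathcal C)\le r}|f_g(z)|\,dz\le C_k\,r\,\|\nabla f_g\|_{L^1}\prec rg.\tag{26}$$
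To prove it, note that almost every line parallel to a coordinate axis meets the boundary of a convex set at most twice. On such a line, $\sup|f_g|\le\int|\partial_af_g|$. The surface integral of $|f_g|$ over a convex boundary is therefore at most $C_k\|\nabla f_g\|_{L^1}$. The outer and inner parallel sets $\mathcal C^{u}$ and $\mathcal C^{-u}$ are convex, so the coarea formula gives (26).

Take $r=n^\varepsilon\rho$. Positivity of $\mu_g$ and $Q$, and the decay of $Q$, give
$$(\mu_g*Q_\rho)(\mathcal C^{-r})-n^{-2}\le\mu_g(\mathcal C)\le(\mu_g*Q_\rho)(\mathcal C^{r})+n^{-2}.$$
With (24) and (26), this proves (25) for $G=1_{\mathcal C}$.

Since $\int Gf_g=\int G*K_\delta\,d\mu_g$, the first assertion follows by summing (25) over the $O(\log n)$ values of $g$ and using (22). For the second, apply (25) to the outer and inner parallel sets, use (26), and sum in the same way. ∎

## 8. Proofs of the results

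**Proof of Theorem 1.** Put $Z=Y(M)+s(\kappa)\mathbf 1$ and $Z'=Y(M')+s(\kappa')\mathbf 1$. Then (1) compares $Z$ with $Z'$.

Suppose first that the ensembles are admissible. The class $\mathcal T$ is translation invariant. So we may condition on $\xi$ and use Proposition 17 to replace $G$ by $G*K_\delta$, at a cost $O_\prec(n^{-1+14\varepsilon})$.

By Lemmas 8 and 14, $Z$ equals the corresponding coordinates of $\widetilde Z$ outside an event of probability $O_\prec(\delta^2)$. The same holds for $Z'$. Proposition 13 now gives
$$\mathbb EG(Z)-\mathbb EG(Z')\prec n^{-1+14\varepsilon}.$$
Only finitely many expansions have been used, and their orders depend only on $\varepsilon$ and $k$. Choose $\nu$ so small that all the resulting factors $n^{C\nu}$ are below $n^{\varepsilon/2}$. Together with Proposition 17, this proves (1) and (2), with $15\varepsilon$, for admissible ensembles.

In general, take $C_0\ge4+12/\nu$. Then
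$$\mathbb E\big[|\zeta_{ij}|^m1(|\zeta_{ij}|>n^\nu/2)\big]=O(n^{-12})\qquad(0\le m\le4).$$
Truncate each entry at $n^\nu/2$ and recentre it. Restore its covariance by a real linear map $\mathrm{Id}+O(n^{-12})$. The new ensembles are admissible, and $\kappa,\kappa'$ change by $O(n^{-12})$.

With probability $1-O(n^{-10})$, every entry changes by $O(n^{-11})$. By Weyl's inequality and (3), the vectors $Y,Z,Z'$ then change by $O(n^{-5})$, apart from a negligible event. This is harmless for Lipschitz functions. For convex sets it is harmless by the boundary estimate already proved for the truncated ensembles. ∎

The truncation also shows that the rigidity bound in (3) holds for the original ensembles outside an event of probability $O(n^{-10})$. We use this below.

**Proof of Corollary 2.** Both ensembles use the same map $h_\kappa$, and the Gaussian term in (1) vanishes. On $[c_*/2,9]$, the map $h_\kappa$ is increasing and $nh_\kappa^{-1}$ has a bounded Lipschitz constant. So products of intervals and bounded Lipschitz functions transfer to the $Y$ coordinates, and (1) applies. ∎

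**Proof of Corollary 3.** By rigidity in the bulk,
$$n(\lambda_{i+1}-\lambda_i)=\gamma_i(Y_{i+1}-Y_i)+O_\prec(n^{-1}).$$
The half-plane $\{\gamma_i(z_2-z_1)\le ns\}$ is convex and invariant under translation by multiples of $\mathbf 1$. Apply (1) to it, and use (2) to absorb the error term. ∎

**Proof of Corollary 4.** Take $M'$ Gaussian, so that $\bar\kappa=\max(\kappa,0)$. We have $\gamma-1-y=\pm2\sqrt y$ and $\lambda_{i_a}-\gamma\prec n^{-2/3}$. Therefore
$$n^{2/3}\big(e^{Z_a/n}-\gamma\big)=A_a+\gamma n^{-1/3}s(\kappa)+O_\prec(n^{-1}).$$
The left side is a Lipschitz function of $Z_a$ on the relevant range. By Theorem 1, for bounded Lipschitz $G$,
$$\mathbb EG\big(A+\gamma n^{-1/3}s(\kappa)\mathbf 1\big)=\mathbb EG\big(A^{\rm G}+\gamma n^{-1/3}s(0)\mathbf 1\big)+O(n^{-1+\varepsilon}).\tag{27}$$
Applied to $(\mathbf 1\cdot\nabla)^2G$, this shows that the expectations of $(\mathbf 1\cdot\nabla)^2G$ at $A$ and at $A^{\rm G}$ differ by $O(n^{-1/3})$.

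Now expand both sides of (27) to second order in $\xi$. The linear terms vanish and the remainders are $O(n^{-1})$. Since $\mathbb Es(0)^2-\mathbb Es(\kappa)^2=\kappa/y$, the corollary follows. ∎

**Proof of Proposition 5.** Let $\zeta$ be a real standard Gaussian. Let $\zeta'$ equal $\pm\sqrt3$ with probability $1/6$ each, and $0$ otherwise. These variables match to order five, and their sixth moments are $15$ and $9$.

In the expansion of $\operatorname{tr}W^3$, only the $np$ terms that use a single entry six times have different expectations. Hence
$$\mathbb E\operatorname{tr}W^3-\mathbb E\operatorname{tr}W'^3=6y/n.$$
Let $d_*$ be the largest Kolmogorov distance between $\lambda_i$ and $\lambda_i'$ over all $i$. By (3),
$$|\mathbb E\lambda_i^3-\mathbb E\lambda_i'^3|\le Cn^{\varepsilon/2}d_i\,d_*+O(n^{-10}).$$
Since $\sum_id_i=O(1)$, summing over $i$ gives $d_*\ge c\,n^{-1-\varepsilon/2}$. ∎
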